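\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{notation}[lemma]{Notation}
\numberwithin{equation}{section}

\begin{document}
\title[Analytic converging shocks in Guderley's problem]{Infinitely many analytic converging shocks in Guderley's problem, by unfolding of the sonic saddle-node}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper treats the self-similar converging shock waves of an ideal gas, in cylindrical and spherical symmetry. Their similarity exponent is traditionally selected by asking that the flow be analytic behind the shock. We prove that, for every adiabatic index $\gamma\geq 2$, infinitely many exponents meet this requirement. Existence of one such exponent had been proved for $\gamma\leq 3$, so it now holds for all $\gamma>1$. The exponents accumulate at an explicit value, at which the sonic point is a saddle-node. We unfold this point and take the parameter in a complex sector so large that the relevant invariant is either identically zero or not flat. No Stokes constant has to be evaluated, and no computer is used.
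\end{abstract}

\maketitle

\section{Introduction}

This paper deals with radial solutions of the Euler equations of an ideal gas,
\begin{equation}\label{E:Euler}
\varrho_t+\operatorname{div}(\varrho u)=0,\quad
\varrho(u_t+u\cdot\nabla u)+\nabla p=0,\quad
p_t+u\cdot\nabla p+\gamma p\operatorname{div}u=0,
\end{equation}
with $\gamma>1$, in dimension $d=2$ or $3$. We study the self-similar flows in which a strong shock of radius $(-t)^{1/\lambda}$ converges into a gas at rest.

These flows were introduced by G.~Guderley \cite{Gu} in 1942. The exponent $\lambda$ is not fixed by dimensional analysis. The equations reduce to a planar vector field, and the orbit issued from the shock has to cross the sonic line at a singular point. The usual rule is to keep the exponents for which the crossing is analytic, and we call them \emph{admissible}. Two questions arise. Is there an admissible exponent for every $\gamma$? Does the rule select only one?

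The numerical studies of K.V.~Brushlinskii and Ya.M.~Kazhdan \cite{BK} and of R.B.~Lazarus \cite{La} indicate that the sonic point changes from a saddle to a node near $\gamma=1.9$, and that further solutions, analytic or not, occur for larger $\gamma$. A rigorous construction came much later: J.~Jang, J.~Liu and M.~Schrecker \cite{JLS} proved that an admissible exponent exists for $1<\gamma\leq3$. The radial stability of the Guderley shock is studied by G.~Cialdea \cite{Ci}. We know of no proof of existence for $\gamma>3$, and of no proof that two admissible exponents exist for one value of $\gamma$.

We answer both questions. \emph{For $d=2,3$ and every $\gamma\geq2$, there are infinitely many admissible exponents} (Theorem~\ref{T:main}). Together with \cite{JLS}, this gives existence for all $\gamma>1$.

The method comes from the work of C.~Lambert and C.~Rousseau \cite{LR} on the confluence of two singular points of a linear system. They single out solutions by their behavior along paths spiraling to the singular points, and confine them with a cone condition. They let the parameter turn in a sector wider than the one on which the usual local bases converge, and they obtain summable invariants by comparing the two constructions on the auto-intersection. We apply this scheme to the distance between the orbit of the shock and the complex continuation of a separatrix. Being summable, this distance has a leading term unless it vanishes identically, and a leading term is enough to produce infinitely many analytic crossings. Identical vanishing is then excluded by continuation in $\lambda$, far from the saddle-node. For nonlinear equations, unfolded center manifolds were constructed by C.~Rousseau and L.~Teyssier \cite{RT} and by M.~Klime\v{s} \cite{Kl}. Their relation to the resonances of the node is explained in \cite{Ro}.

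The idea of looking for smooth solutions near a sonic saddle-node is due to F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel \cite{MRRS}. They treat isentropic flows without shocks, assuming that a certain constant, studied numerically, is not zero. K.U.~Kristiansen and P.~Szmolyan \cite{KS} analyze the same mechanism for a class of saddle-nodes with nonanalytic center manifold. F.~Shao, S.~Wang, D.~Wei and Z.~Zhang \cite{SWWZ} handle a triple point with computer assistance. Our argument needs no such hypothesis, and it treats double and triple points together.

Section~\ref{S:plane} describes the phase plane and states the main theorem. In Section~\ref{S:orbit}, we follow the orbit of the shock up to the sonic point. Section~\ref{S:unfolding}, which does not involve gas dynamics, contains the unfolding argument (Theorem~\ref{T:passage}). The admissible exponents are realized in Section~\ref{S:realization}.

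\section{The Guderley problem and its phase plane}\label{S:plane}

\subsection{The reduced system}

\begin{notation}
We let $r$ be the radius, $c=\sqrt{\gamma p/\varrho}$ the sound speed, and
\[
\xi=\frac{r}{(-t)^{1/\lambda}},\quad \alpha=\lambda-1,\quad \ell=\frac2{\gamma-1},\quad q=\frac2\gamma,\quad \beta=\frac{\gamma+1}2 .
\]
We often use $\gamma\ell=\ell+2$, $\beta=1+1/\ell$ and $q/\ell=1-q/2$.
\end{notation}

\begin{definition}\label{D:admissible}
An exponent $\lambda>1$ is \emph{admissible} if there is a flow, defined for $t<0$, with the following properties. For $\xi<1$, we have $\varrho=1$ and $u=p=0$. For $\xi\geq1$, the flow solves (\ref{E:Euler}), and its radial velocity, sound speed and density are
\[
u=\frac{r}{\lambda t}\,w(\xi),\qquad c=-\frac r{\lambda t}\,\sigma(\xi),\qquad \varrho=\varrho(\xi).
\]
The functions $w,\sigma,\varrho$ are real analytic on $[1,\infty)$, with $\sigma,\varrho>0$ and $w,\sigma\to0$ at infinity. They satisfy the Rankine--Hugoniot conditions
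\begin{equation}\label{E:RH}
w(1)=\frac2{\gamma+1},\qquad \sigma(1)^2=\frac{2\gamma(\gamma-1)}{(\gamma+1)^2},\qquad \varrho(1)=\frac{\gamma+1}{\gamma-1}.
\end{equation}
\end{definition}

Let a prime on $w,\sigma,\varrho,n,z$ denote $\xi\,d/d\xi$. The equations (\ref{E:Euler}) become
\begin{gather*}
(1-w)\frac{\varrho'}\varrho=w'+dw,\qquad (1-w)\frac{\sigma'}\sigma+\lambda-w=\frac{w'+dw}\ell,\\
(1-w)w'+w(\lambda-w)=\frac{\sigma^2}\gamma\Big(\frac{\varrho'}\varrho+2+2\frac{\sigma'}\sigma\Big).
\end{gather*}
We use the coordinates $(n,z)$ given by
\[
y=1+n=\frac1{1-w},\qquad Z=1+z=\frac{\sigma^2}{(1-w)^2},
\]
and the polynomials
\begin{align*}
B&=dn-q\alpha y, & R&=n(1+\alpha y)-B=\alpha y(n+q)-(d-1)n,\\
E&=1+\alpha y-dn/\ell, & H&=\beta B+E=1+dn-q\alpha y/2,\\
F&=R-Bz, & G&=\beta R-Hz=\beta F-Ez .
\end{align*}
The first two equations read
\begin{equation}\label{E:density}
\frac{\varrho'}\varrho=\frac{n'}y+dn,\qquad \frac{\sigma'}\sigma=\frac1\ell\Big(\frac{n'}y+dn\Big)-\alpha y-1,
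\end{equation}
and the third becomes $n'/y+n(1+\alpha y)=Z(n'/y+B)$. Hence $zn'=yF$ and $zz'=2ZG$. With a new time $\tau$, we obtain
\begin{equation}\label{E:field}
\dot n=yF,\qquad \dot z=2ZG,\qquad d\log\xi=z\,d\tau .
\end{equation}
The density is recovered from (\ref{E:density}) by a quadrature. The \emph{sonic line} is $z=0$. Above it $\xi$ increases with $\tau$, and below it $\xi$ increases when $\tau$ decreases. The conditions (\ref{E:RH}) and the condition at infinity correspond to the points
\[
S=(\ell,\ell+1),\qquad O=(0,-1).
\]

\begin{remark}
Near $w=\sigma=0$, the system for $(w',\sigma')$ is analytic with linear part $-\lambda\,\mathrm{Id}$. By Poincar\'e's linearization theorem and (\ref{E:density}), $w,\sigma,\varrho$ are analytic functions of $\xi^{-\lambda}=-t/r^\lambda$ near $0$. So the flows of Definition~\ref{D:admissible} extend analytically across $t=0$ for $r>0$.
\end{remark}

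\subsection{The sonic point}
From now on, $d\in\{2,3\}$ and $\gamma\geq2$, so that $\ell\leq2$ and $q\leq1$. We parametrize the exponent by a root $m$ of $R$:
\begin{equation}\label{E:alpha}
\alpha=\frac{(d-1)m}{(1+m)(m+q)},\qquad R=\alpha(n-m)(n-m'),\qquad m'=\frac qm .
\end{equation}
Then $\alpha$ is increasing for $0<m\leq\sqrt q$, and $P=(m,0)$ is a singular point of (\ref{E:field}). We have
\[
(m+q)E(m)=e(m):=q+\frac{dq}2m-\frac d\ell m^2 .
\]
Let $m_E$ be the positive root of $e$, let
\[
m_*=\min(\sqrt q,\,m_E),
\]
and let $\lambda_*$ be the exponent corresponding to $m_*$. For instance, $\lambda_*=(d+3)/4$ if $\gamma=2$, and $\lambda_*=8/5$ if $\gamma=d=3$.

\begin{lemma}\label{L:signs}
We have $\ell/\sqrt d<m_E<\ell$. If $0<m\leq m_*$, then $m\leq1$ and $\alpha<1$. Moreover $H>0$ for $n\geq0$, $B>0$ for $n\geq m$, and $E$ is decreasing, with a zero $n_E\geq m$. Equality $n_E=m$ holds only for $m=m_E$.
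\end{lemma}

\begin{proof}
We have $e(\ell/\sqrt d)=(\sqrt d-1)q\ell/2>0$ and $e(\ell)=(1-d)q<0$. The bound $\alpha<1$ is clear for $d=2$. For $d=3$, it means $m^2-(1-q)m+q>0$, which holds if $q\geq\frac12$. If $q<\frac12$, then $e(q)=q(3q-2)<0$, so $m<q$ and the bound holds again. The rest follows from $\alpha<1$ and $B(m)=m(dm+q)/(m+q)$.
\end{proof}

\begin{lemma}\label{L:node}
For $0<m<m_*$, the point $P$ is a node with eigenvalues $\Lambda_s<\Lambda_w<0$. The slope $dz/dn$ is positive in the strong direction and negative in the weak direction. The ratio $\kappa=\Lambda_s/\Lambda_w$ has a positive derivative in $m$ and tends to infinity as $m\to m_*$. For $m=m_*$, we have $\Lambda_s<\Lambda_w=0$, the strong slope is positive, and the weak slope is at most $0$.
\end{lemma}

\begin{proof}
The Jacobian matrix at $P$ is
\[
\begin{pmatrix} yR_n&-yB\\ 2\beta R_n&-2H\end{pmatrix},\qquad yR_n=-\frac{(d-1)(q-m^2)}{m+q}.
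\]
Its trace is $-j(m)/(m+q)$, with $j(m)=(d+1)(q+qm+m^2)+2m$, and its determinant is $-2yR_nE$. For $m<m_*$, its characteristic polynomial takes the negative value $2\beta yBR_n$ at $-2H$. So $\Lambda_s<-2H<\Lambda_w<0$. The slope associated with an eigenvalue $\Lambda$ is
\begin{equation}\label{E:slope}
\frac{dz}{dn}=\frac{2\beta R_n}{\Lambda+2H},
\end{equation}
which gives the signs. Next,
\[
\kappa+\frac1\kappa+2=\frac{j(m)^2}{2(d-1)(q-m^2)e(m)} .
\]
Since $m,q\leq1$, we have $dj/dm\geq j$. Since $\log e$ is concave, its derivative is at most $d/2$. So the logarithmic derivative of the right side is at least $2-d/2>0$. For $m=m_*$, the determinant vanishes and the two slopes are $2H/(yB)$ and $R_n/B$.
\end{proof}

We can now state the main result.

\begin{theorem}\label{T:main}
Let $d\in\{2,3\}$ and $\gamma\geq2$. There exists $\lambda_0\in(1,\lambda_*)$ such that the admissible exponents in $[\lambda_0,\lambda_*)$ form an infinite sequence
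\[
\lambda_0<\lambda_1<\lambda_2<\cdots,\qquad \lambda_i\to\lambda_* .
\]
The solution with exponent $\lambda_0$ crosses $P$ in the strong direction, and the others cross it in the weak direction. For every large integer $N$ of a suitable parity, one of these exponents satisfies $N\leq\kappa\leq N+1$.
\end{theorem}

Since an admissible exponent exists for $1<\gamma\leq3$ and $d=2,3$ by \cite{JLS}, we obtain:

\begin{corollary}
In dimensions $2$ and $3$, Guderley's problem has a solution analytic behind the shock for every $\gamma>1$.
\end{corollary}

\subsection{The flow below the sonic line}
We write $n_+=\min(m',n_E)$. For $m<m_*$, we have $n_+>m$.

\begin{lemma}\label{L:outer}
Let $0<m<m_*$. Consider a point with $-1<z<0$ such that either $-1<n\leq m$, or $m<n<n_+$ and $F=0$. As $\tau\to-\infty$, its orbit stays in $z<0$ and tends to $O$. Along it, $\xi\to\infty$.
\end{lemma}

\begin{proof}
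Let $n_1$ be the larger of $m$ and the abscissa of the point, and let
\[
\mathcal O=\{-1<n\leq m,\ -1<z<0\}\cup\{m<n\leq n_1,\ -1<z\leq R/B\}.
\]
We claim that $G>0$ on the closure of $\mathcal O$, except at $P$. For $n>m$, this follows from $G=\beta F-Ez$, with $F\geq0$ and $E>0$. For $n\leq m$, we write $G=\beta RZ-z(\beta R+H)$, where $R>0$ if $n<m$, and
\[
\beta R+H=\beta n(1+\alpha y)+E=y(1+\alpha y)+\frac n\ell(1+\alpha y-d).
\]
The middle expression is positive for $0\leq n\leq m$, and the last one for $-1\leq n\leq0$.

The lines $n=-1$ and $z=-1$ are invariant. On $F=0$, $n>m$, we have $\dot F=-2BZG<0$, and on $n=n_1$ we have $F\geq0$. So the orbit stays in $\mathcal O$ as $\tau$ decreases, and $z$ decreases to $-1$. On $z=-1$, we have $\dot n=yn(1+\alpha y)$. The point $O$ is a repelling node, with eigenvalues $\lambda$ and $2\lambda$. The point $(-1,-1)$ is a saddle whose unstable manifold lies in $n=-1$. Hence the orbit tends to $O$, and $\xi\to\infty$ by (\ref{E:field}).
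\end{proof}

\section{The orbit of the shock point}\label{S:orbit}

\subsection{The strong separatrix}
For $0<m\leq m_*$, let $\Gamma_m$ be the branch in $z>0$ of the strong stable manifold of $P$. This manifold is an analytic curve, depending continuously on $m$.

\begin{lemma}\label{L:lower}
We have $F<0$ and $G<0$ on $\mathcal D=\{m<n\leq\ell,\ z\geq n-m\}$. Starting from $P$, the curve $\Gamma_m$ is an increasing graph in $\mathcal D$, until it meets $n=\ell$ or $z=\ell+1$. It meets these lines transversally.
\end{lemma}

\begin{proof}
On the line $z=n-m$, we have $F=-z(B-\vartheta)$ and $G=-z(H-\beta\vartheta)$, with $\vartheta=\alpha(n-m')$. The function $B-\vartheta$ is positive at $n=m$, and has slope $d-q\alpha-\alpha>0$. For $n\leq\ell$,
\[
(H-\beta\vartheta)-(B-\vartheta)=1+q\alpha y/2-\vartheta/\ell>0 .
\]
Also $2Z\geq y$ on this line, because $m\leq1$. Therefore
\begin{equation}\label{E:lower}
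2Z(H-\beta\vartheta)>y(B-\vartheta)>0\qquad(m\leq n\leq\ell).
\end{equation}
So $F,G<0$ on the line for $n>m$, and the vector field has slope greater than $1$ there. Since $B,H>0$, we have $F,G<0$ above the line as well.

The strong slope at $P$ is the positive zero of $s\mapsto y(sB-R_n)-2H+2\beta R_n/s$. This function is increasing, and it is negative at $s=1$ by (\ref{E:lower}). So $\Gamma_m$ starts above the line, and cannot cross it.
\end{proof}

\begin{definition}
We call $m$ \emph{low} if $\Gamma_m$ meets $n=\ell$ below $S$, and \emph{high} if it meets $z=\ell+1$ to the left of $S$. Both conditions are open. If neither holds, then $S\in\Gamma_m$.
\end{definition}

\begin{lemma}\label{L:barrier}
The value $m=m_*$ is low.
\end{lemma}

\begin{proof}
Let $y_0=1+m$ and $X=Z/y$. On $\Gamma_m$, put $h=-R/z$ and $D=B+h=-F/z>0$. From $\dot X/X=2G-F=\gamma F-2Ez$ and $\gamma B+2E=2+dn$, we get
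\begin{equation}\label{E:Theta}
\Theta:=\frac{d\log X}{d\log n}=\frac ny\Big(\gamma+\frac{2E}D\Big)=\frac ny\cdot\frac{2+dn+\gamma h}{B+h}.
\end{equation}
We will choose $\varsigma>1$ such that
\begin{equation}\label{E:end}
\Big(\frac\ell m\Big)^{\varsigma}<\frac{(\ell+2)y_0}{\ell+1},
\end{equation}
and prove that $\Gamma_m$ stays below the curve $X=(n/m)^\varsigma/y_0$. On this curve $Z<\ell+2$ for $n\leq\ell$, so the lemma will follow. It suffices to check that $\Theta<\varsigma$ at $P$ and at any point of contact with $m<n\leq\ell$. At such a point,
\begin{equation}\label{E:contact}
z\geq(n/m)^\varsigma-1\geq\varsigma(n-m)/m .
\end{equation}

\emph{Case $m=m_E$.} Let $\mu=m/\ell\in(1/\sqrt d,1)$ and $\varsigma=2\mu$. Since $\mu>\frac12$, we have $\mu^{-2\mu}<2$, while the right side of (\ref{E:end}) exceeds $(\ell+2)^2/(2\ell+2)\geq2$. This gives (\ref{E:end}). Here $E=-\lambda(n-m)/m$, so
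\[
\Theta=\frac{\gamma m}{y_0}+\frac{n-m}y\Big(\frac\gamma{y_0}-\frac{2\lambda n}{mD}\Big),\qquad \frac{\gamma m}{y_0}=\frac{(\ell+2)\mu}{1+\ell\mu}<\varsigma .
\]
Since $\gamma D=2+dn+\gamma h+2\lambda(n-m)/m$, the parenthesis is at most $0$ exactly when
\begin{equation}\label{E:need}
\gamma h\leq2\alpha+(2\lambda-d)n .
\end{equation}
If $n\leq m'$, then (\ref{E:alpha}) and (\ref{E:contact}) give
\[
\gamma h\leq\frac{\alpha(2-\gamma mn)}\varsigma=\frac{2\alpha}\varsigma-\frac{\ell+2}2\alpha n\leq2\alpha-\alpha n .
\]
If $n>m'$, then $\gamma h<0\leq2\alpha-\alpha n$, since $n\leq2$. So (\ref{E:need}) holds as soon as $3\alpha\geq d-2$. This is clear for $d=2$. For $d=3$, the relation $E(m)=0$ gives $\alpha=(3\mu-1)/y_0>(\sqrt3-1)/2>\frac13$.

\emph{Case $m=\sqrt q$.} Let $\varsigma=\frac75$. Here $\ell/m=2m/(2-m^2)\leq2m$, so
\[
(\ell/m)^{\varsigma}\leq2^{7/5}m<\tfrac83m\leq\tfrac43y_0 ,
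\]
which gives (\ref{E:end}). By (\ref{E:Theta}), the inequality $\Theta<\varsigma$ means
\[
Q(n)+h(\varsigma y-\gamma n)>0,\qquad Q(n)=\varsigma yB-n(2+dn).
\]
Since $m'=m$, we have $h=0$ at $P$, and $-(n-m)/\varsigma\leq h\leq0$ at a point of contact. Moreover $\varsigma y-\gamma n\leq\varsigma y_0-2/m\leq\frac45$. So it suffices to prove that $Q(n)>\frac47(n-m)$ for $n\geq m$. We have $q\alpha=(d-1)m^2/y_0^2\leq(d-1)/4$. Hence $\varsigma(d-q\alpha)>d$, and $Q$ is convex. Using $m^2/y_0\leq m/2$, we find
\[
Q(m)=m\big(\varsigma(d+m)-2-dm\big),\qquad Q_n(m)\geq\varsigma\big(d+(d+1)m\big)-2-2dm .
\]
For $d=2$, the two right sides are $m(4-3m)/5$ and $(4+m)/5$. For $d=3$, they are $m(11-8m)/5$ and $(11-2m)/5$. So $Q(m)>0$ and $Q_n(m)>\frac47$.
\end{proof}

\subsection{Arrival at the sonic point}

\begin{proposition}\label{P:arrival}
There exists $m_0\in(0,m_*)$ with $S\in\Gamma_{m_0}$ and with the following property. For $m_0<m\leq m_*$, the orbit of $S$ stays in $z>0$ and tends to $P$ in the weak direction. Ultimately, it satisfies $n<m$ and $\dot n>0$.
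\end{proposition}

\begin{proof}
Suppose that $m$ is low. As long as $n>m$, the orbit of $S$ stays above $\Gamma_m$, and $n$ and $z$ decrease. If this lasted forever, the orbit would tend to $P$ between $\Gamma_m$ and the vertical. This is impossible by Lemma~\ref{L:node}, since an orbit tending to $P$ lies on the strong manifold or is tangent to the weak direction. So the orbit enters the rectangle $0<n<m$, $0<z<\ell+1$.

It cannot leave this rectangle. Indeed, $F=q\alpha Z>0$ on the left side, $F=-Bz<0$ on the right side, and $G=\beta R>0$ on the bottom. On the line $z=\ell+1$, the function $G$ is convex in $n$, with negative values $(\ell+1)(\alpha-1)$ at $n=0$ and $(\ell+1)^2(2\alpha-d)$ at $n=\ell$.

In the rectangle, $F=0$ implies $B>0$ and $\dot F=2BZEz>0$. So $F$ changes sign at most once, $n$ is ultimately monotone, and the orbit tends to a singular point. This can only be $P$. Since $n<m$, we ultimately have $\dot n>0$, and the direction is the weak one.

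We now show that small values of $m$ are not low. For $\alpha=0$, the field is
\[
\dot n=-yn(d-1+dz),\qquad \dot z=-2Z\big(\beta(d-1)n+(1+dn)z\big).
\]
Along the orbit of $S$, and while $z>0$, both $n$ and $z$ decay exponentially. Since $d\leq3$, the quotient $\psi=z/n$ satisfies $\dot\psi\leq-2\beta+C(n+z)\psi$ for some constant $C$. As $n+z$ is integrable, $\psi$ vanishes in finite time. So the orbit crosses the sonic line transversally, and this persists for small $m$.

Let $(m_0,m_*]$ be the component of the set of low values which contains $m_*$ (Lemma~\ref{L:barrier}). Then $m_0>0$, and $m_0$ is neither low nor high.
\end{proof}

\subsection{Analytic arrivals are isolated}
Let $\mathcal A$ be the set of $m\in(m_0,m_*)$ for which the orbit of $S$ is contained, near $P$, in a smooth analytic curve through $P$.

\begin{proposition}\label{P:discrete}
The set $\mathcal A$ has no accumulation point in $[m_0,m_*)$.
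\end{proposition}

\begin{proof}
Let $m_1\in[m_0,m_*)$. We use the Poincar\'e--Dulac theorem with parameters \cite{Br}. For $m$ near $m_1$, it gives analytic coordinates $(U,W)$ centered at $P$, depending analytically on $m$, in which the field is
\[
\dot U=\Lambda_wU,\qquad \dot W=\Lambda_sW+L(m)U^N .
\]
Here $N=\kappa(m_1)\geq2$ if this number is an integer, and the last term is absent otherwise. Let $(U_0(m),W_0(m))$ be the position of the orbit of $S$ at a fixed large time. It is analytic in $m$, and $U_0\neq0$ for $m>m_0$.

The orbits with $U\neq0$ are $W=LU^N/(N\Lambda_w-\Lambda_s)+C|U|^\kappa$ if $\kappa\neq N$. They are $W=U^N(C+L\Lambda_w^{-1}\log|U|)$ if $\kappa=N$. Hence, near $m_1$ and for $m>m_0$, the set $\mathcal A$ is given by the analytic equation
\begin{equation}\label{E:analytic}
W_0=0\quad\text{if }\kappa(m_1)\notin\mathbb N,\qquad (N\Lambda_w-\Lambda_s)W_0=LU_0^N\quad\text{if }\kappa(m_1)=N .
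\end{equation}

For $m_1=m_0$, the orbit lies on the strong manifold, so $U_0(m_0)=0$ and $W_0(m_0)\neq0$. The first equation then fails at $m_0$. In the second, the left side has a simple zero at $m_0$ by Lemma~\ref{L:node}, while the right side vanishes to order at least $2$. So (\ref{E:analytic}) is not an identity near $m_0$. By the identity theorem and connectedness, it is an identity near no point of $[m_0,m_*)$.
\end{proof}

\section{Analytic passage through the node of an unfolded saddle-node}\label{S:unfolding}

In this section, $k=1$ or $2$, and $p_\delta(x)=x^{k-1}(x^2-\delta^2)$. We consider
\begin{equation}\label{E:prenormal}
p_\delta(x)\frac{d\eta}{dx}=A(x,\delta,\eta),\qquad A(0,0,0)=0,\quad a_0=A_\eta(0,0,0)>0,
\end{equation}
where $A$ is holomorphic near the origin and real for real arguments. We fix $\rho\in(0,\frac12)$ and $\rho'>0$ such that
\begin{equation}\label{E:small}
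|A_\eta-a_0|\leq\frac{a_0}{10},\qquad |A(x,\delta,0)|\leq\frac{a_0\rho}{10}\qquad(|\eta|\leq\rho,\ |x|,|\delta|\leq\rho').
\end{equation}

By Rouch\'e's theorem, (\ref{E:prenormal}) has exactly one singular point with $|\eta|<\rho$ above each zero of $p_\delta$. Its \emph{exponent} is $A_\eta/\partial_xp_\delta$. When the exponent is not a positive integer, the theorem of Briot and Bouquet gives a unique holomorphic solution through the point, and this solution is holomorphic in $\delta$ \cite{Hi}.

For small $\delta>0$, the point $(\delta,\eta_*)$ above $x=\delta$ is a node. Its exponent $\nu(\delta)$ is monotone and equivalent to $a_0/(2\delta^k)$, since $\delta^k\nu$ is analytic at $0$. The next zero to the left, which is $-\delta$ for $k=1$ and $0$ for $k=2$, carries a saddle. We denote by $\eta_\Sigma$ the holomorphic solution through this saddle.

\subsection{The time coordinate}
Let $\epsilon=\delta^k$ and $\Xi(s)=-\epsilon\coth(\epsilon s)$. We define $x(s)$ by
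\[
x=\Xi\quad(k=1),\qquad x^2=\tfrac12(\Xi+\epsilon)\quad(k=2).
\]
Then $dx/ds=p_\delta(x)$, and (\ref{E:prenormal}) becomes $d\eta/ds=A$. The poles of $\Xi$ are the points of $(\pi i/\epsilon)\mathbb Z$. If $s$ is at distance at least $\Delta$ from them, then $|\Xi|\leq C(|\epsilon|+1/\Delta)$, with an absolute constant $C$. So, for $T$ large and $|\epsilon|T<\frac18$, we have $|x|\leq\rho'$ at distance at least $T/2$ from the poles.

We fix such a $T$, which can be taken as large as we wish, and we keep $|\epsilon|T<\frac18$. Let $x_0(\delta)=x(-T)$, chosen holomorphic in $\delta$ with $x_0(0)>0$. For $k=2$, the function $\Xi+\epsilon$ has no zero, and the branch of $x$ is obtained by continuation from $s=-T$.

\begin{lemma}\label{L:cone}
Let a path stay at distance at least $T/2$ from the poles, with a tangent making an angle at most $3\pi/8$ with the positive real axis. When the path is traveled backwards, a solution in the disk $|\eta|\leq\rho$ remains in it. Over a length $l$, the distance between two such solutions is multiplied by at most $e^{-a_0l/5}$.
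\end{lemma}

\begin{proof}
We have $d\eta/dl=-e^{i\theta}A$ with $\cos\theta>\frac13$. By (\ref{E:small}), on $|\eta|=\rho$,
\[
\Re(\bar\eta\,d\eta/dl)\leq-a_0\rho^2\big(\tfrac13-\tfrac15\big)<0 .
\]
Similarly, the logarithmic derivative of the distance is at most $-a_0(\frac13-\frac1{10})$.
\end{proof}

\subsection{Sectors in the parameter space}
For each $\omega$ with $\omega^{2k}=1$, let
\[
\mathcal S_\omega=\Big\{0<|\delta|<\delta_0,\ |\arg(\delta/\omega)|<\frac{2\pi}{3k}\Big\},
\]
with $\delta_0$ small. These sectors cover a punctured disk, and their opening is greater than $\pi/k$.

For $\delta\in\mathcal S_\omega$, put $\epsilon_\omega=(\delta/\omega)^k=\pm\epsilon$ and $\varphi=\arg\epsilon_\omega\in(-\frac{2\pi}3,\frac{2\pi}3)$. We consider the broken lines
\begin{equation}\label{E:path}
-T\ \longrightarrow\ iT\ \longrightarrow\ iT+l_0\ \longrightarrow\ \infty\cdot e^{i\theta},\qquad \tfrac18<l_0|\epsilon|<\tfrac14,\quad \Big|\theta+\frac\varphi2\Big|<\frac\pi{24}.
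\end{equation}
They satisfy the hypotheses of Lemma~\ref{L:cone}. Indeed, $|\theta|<3\pi/8$, and $|s|\geq T/\sqrt2$ along them. In the variable $\epsilon_\omega s$, the first two segments lie in the disk of radius $\frac12$, and the ray has direction $\theta+\varphi$, with $|\theta+\varphi|<3\pi/8$. So, in this variable, the distance to the nonzero poles is at least $\pi\cos(3\pi/8)-\frac12>\frac12$.

Along the ray, $\Re(\epsilon_\omega s)\to+\infty$. Hence $\Xi\to-\epsilon_\omega$, and $x$ tends to a zero of $p_\delta$ at which $\partial_xp_\delta$ equals $-2\epsilon_\omega$ or $-\epsilon_\omega$. By (\ref{E:small}), the exponent there is not a positive real number. We take the holomorphic solution at this singular point and continue it backwards along (\ref{E:path}). By Lemma~\ref{L:cone}, it reaches $s=-T$ with a value $f_\omega(\delta)$ of modulus at most $\rho$.

For fixed $\delta$, this value is locally constant in $(l_0,\theta)$, which ranges over a rectangle. So it does not depend on the path. As the same path can be used for nearby values of $\delta$, the function $f_\omega$ is holomorphic on $\mathcal S_\omega$.

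\begin{lemma}\label{L:continuation}
Let $\delta>0$. The solution $\eta_\Sigma$ is defined and real between the saddle and the node, with $|\eta_\Sigma|\leq\rho$. It continues, above the node, to the interval $(\delta,x_0(\delta)]$, and takes the value $f_1(\delta)$ at $x_0(\delta)$. It tends to $\eta_*$ as $x\to\delta$ with $\Im x\geq0$.
\end{lemma}

\begin{proof}
For $\omega=1$, the paths (\ref{E:path}) end at the saddle, and we may take $\theta=0$. Each point of
\[
\Big\{0\leq\Im s\leq\frac\pi{2\epsilon},\quad \Im s\geq\min(T,\,T+\Re s)\Big\}
\]
is joined to $+\infty$, in this domain, by a segment of slope $1$ (possibly empty) and a horizontal ray. By Lemma~\ref{L:cone}, $\eta_\Sigma$ extends to the whole domain, with $|\eta_\Sigma|\leq\rho$.

The upper edge corresponds to the real interval between the saddle and the node. There $\eta_\Sigma$ is real, by uniqueness of the germ at the saddle. The edge $(-\infty,-T]$ corresponds to $(\delta,x_0(\delta)]$, and the left end of the strip to an upper half-neighborhood of $\delta$. Finally, along a horizontal line traveled backwards,
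\begin{equation}\label{E:contract}
\frac d{dl}|\eta-\eta_*|\leq-\frac{a_0}5|\eta-\eta_*|+|A(x,\delta,\eta_*)| ,
\end{equation}
and the last term tends to $0$ as $x\to\delta$.
\end{proof}

\subsection{Comparison on the intersections and summability}

\begin{proposition}\label{P:summable}
Let $g$ be holomorphic at $\delta=0$ and real on the real axis, and let $\Phi=f_1-g$. Each of the functions $\Phi$ and $\Im\Phi$ either vanishes for all small $\delta>0$, or vanishes for no small $\delta>0$.
\end{proposition}

\begin{proof}
On $\mathcal S_\omega\cap\mathcal S_{\omega'}$, the two paths share their part from $-T$ to $iT+1/(8|\epsilon|)$, with the same function $x(s)$. By Lemma~\ref{L:cone},
\[
|f_\omega-f_{\omega'}|\leq2\rho\exp\Big(-\frac{a_0}{40|\delta|^k}\Big).
\]
We use two classical results \cite{RS,Ba}. By the Ramis--Sibuya theorem, bounded holomorphic functions on sectors covering a punctured disk, with differences $O(e^{-C/|\delta|^k})$ for some $C>0$, have an asymptotic expansion of Gevrey order $1/k$. By Watson's lemma, a function having such an expansion on a sector of opening greater than $\pi/k$ is zero if its expansion is zero.

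Thus $\Phi(\delta)$ and $\big(\Phi(\delta)-\overline{\Phi(\bar\delta)}\big)/2i$ have Gevrey expansions on $\mathcal S_1$. Each of them is either zero or equivalent to a nonzero monomial.
\end{proof}

\subsection{The passage through the node}
Let $g$ be as in Proposition~\ref{P:summable}, with $|g(0)|<\rho$. For small $\delta>0$, let $\eta_I$ be the real solution with $\eta_I(x_0(\delta))=g(\delta)$. By Lemma~\ref{L:cone} and (\ref{E:contract}), it is defined on $(\delta,x_0(\delta)]$, stays in the disk $|\eta|\leq\rho$, and tends to $\eta_*$.

\begin{theorem}\label{T:passage}
At least one of the following statements holds.
\begin{enumerate}
\item For every small $\delta>0$, the solution $\eta_I$ is holomorphic at $x=\delta$.
\item For every large integer $N$ of a fixed parity, there is a $\delta>0$ with $N-1\leq\nu(\delta)\leq N$ for which $\eta_I$ is holomorphic at $x=\delta$, and $\eta_I<\eta_\Sigma$ immediately to the left of $\delta$.
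\end{enumerate}
\end{theorem}

\begin{proof}
Put $v=x-\delta$. Near the node, the equation reads $v\,d\eta/dv=\mathcal G(v,\eta)$, with $\mathcal G$ holomorphic, $\mathcal G(0,\eta_*)=0$ and $\mathcal G_\eta(0,\eta_*)=\nu>1$. Consider a solution tending to $\eta_*$ along $v>0$, and a small $v_1>0$. By Gronwall's lemma, the solution stays close to $\eta_*$ along the arc $|v|=v_1$, $|\arg v|\leq\pi$. Along the radii, it then satisfies
\[
\frac{d|\eta-\eta_*|}{d\log|v|}\geq\Big(\nu-\frac14\Big)|\eta-\eta_*|-C|v| .
\]
So it extends to the sector $|\arg v|\leq\pi$, with $\eta-\eta_*=O(|v|^{1/2})$. For two distinct solutions with this bound,
\[
v\frac d{dv}\log\frac{\eta_1-\eta_2}{v^\nu}=\frac{\mathcal G(v,\eta_1)-\mathcal G(v,\eta_2)}{\eta_1-\eta_2}-\nu=O(|v|^{1/2}).
\]
Hence $(\eta_1-\eta_2)/v^\nu$ has a finite limit at $v=0$, which is zero only if $\eta_1=\eta_2$. These estimates are locally uniform in $\delta>0$. Therefore
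\[
K(\delta)=\lim_{v\to0,\ \Im v\geq0}\frac{\eta_\Sigma-\eta_I}{v^\nu}
\]
is continuous, and it vanishes exactly when $\Phi(\delta)=0$.

\emph{If $Ke^{i\pi\nu}$ is real, then $\eta_I$ is holomorphic at $v=0$.} Indeed, on $\arg v=\pi$ we have
\begin{equation}\label{E:left}
\eta_\Sigma-\eta_I=Ke^{i\pi\nu}|v|^\nu+o(|v|^\nu),
\end{equation}
and $\eta_\Sigma$ is real. So $\Im\eta_I=o(|v|^\nu)$ there. The continuations of $\eta_I$ to $\arg v=\pm\pi$ are complex conjugate, so they differ by $o(|v|^\nu)$, and they coincide. Thus $\eta_I$ is single-valued and bounded. In particular, if $\Phi\equiv0$, then (1) holds.

Suppose now that $\Phi\not\equiv0$. By Proposition~\ref{P:summable}, $K(\delta)\neq0$ for small $\delta>0$, and $\Im\Phi$ is zero or has a constant sign. The equation is real, so $\Im\eta_\Sigma$ is either zero on $(\delta,x_0(\delta)]$, or never vanishes there. Since $\Im\eta_\Sigma=\Im\Phi$ at $x_0(\delta)$ and $\Im\eta_\Sigma/v^\nu\to\Im K$, the function $K$ stays in one of the two closed half-planes bounded by $\mathbb R$.

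So $K$ has a continuous argument with values in $[0,\pi]$, or with values in $[-\pi,0]$. In the first case, $\arg K+\pi\nu$ takes the value $2\pi j$ while $\nu$ runs through $[2j-1,2j]$. In the second case, it does so while $\nu$ runs through $[2j,2j+1]$. At such a $\delta$, we have $Ke^{i\pi\nu}>0$. Together with (\ref{E:left}), this proves (2).
\end{proof}

\section{Realization of the admissible exponents}\label{S:realization}

\subsection{Reduction to the prenormal form}
For $m$ near $m_*$, we have $B>0$ near $P$, so we can use the coordinates $n$ and $\zeta=\dot n=yF$. On $F=0$, we have $z=R/B$ and $G=-Ez$. Hence (\ref{E:field}) becomes
\[
\dot n=\zeta,\qquad \dot\zeta=a(n)+\zeta\,b(n,\zeta),\qquad a=\frac{2y(R+B)RE}B,
\]
with $b$ analytic and $b(m,0)=\Lambda_s+\Lambda_w<0$. We put $V=-a/b(n,0)$ and $\zeta=V(1+\eta)$. The orbits satisfy
\begin{equation}\label{E:eta}
V\frac{d\eta}{dn}=b\big(n,V(1+\eta)\big)-\frac{b(n,0)}{1+\eta}-V_n(1+\eta).
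\end{equation}

Up to a unit, $V$ is $(n-m)(n-m')(n-n_E)$. It is positive to the left of $m$, and negative on $(m,n_+)$. At $n=m=m_*$, it has a multiple zero, and the right side of (\ref{E:eta}) reduces to $b(m_*,0)\,\eta/(1+\eta)$. We distinguish three cases.
\begin{itemize}
\item If $m_E<\sqrt q$, we take $k=1$, $\delta=(n_E-m)/2$ and $x=(n_E+m)/2-n$. Note that $n_E-m$ has a simple zero at $m_*$, since $e$ has one.
\item If $m_E>\sqrt q$, we take $k=1$, $\delta=(m'-m)/2$ and $x=(m'+m)/2-n$.
\item If $m_E=\sqrt q$, we take $k=2$. Let $\hat x=(\sqrt q-n)/(\sqrt q+n)$, and let $\delta$ be its value at $n=m$. Then $m'$ corresponds to $-\delta$. The point $n_E$ corresponds to a value $\chi(\delta)$ with $\chi(0)=0$. The function $\chi$ is even, because $\alpha$ is invariant under $m\mapsto m'$. So $\chi/\delta^2$ is analytic, and $x=(\hat x-\chi)/(1-\hat x\chi/\delta^2)$ sends $m,n_E,m'$ to $\delta,0,-\delta$.
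\end{itemize}

In each case, $\delta$ is an analytic parameter near $m_*$, positive for $m<m_*$, and $x$ is an analytic coordinate, decreasing in $n$. Moreover $V\,dx/dn$ is the product of $-p_\delta(x)$ by a positive unit. So (\ref{E:eta}) has the form (\ref{E:prenormal}). The node is at $n=m$, and the saddle at $n=n_+$.

At a simple zero of $V$, let $\Lambda,\tilde\Lambda$ be the two eigenvalues. The direction of $\Lambda$ is $\zeta=\Lambda\,dn$, and $V_n=\Lambda\tilde\Lambda/(\Lambda+\tilde\Lambda)$. So this direction corresponds to $\eta=\Lambda/\tilde\Lambda$, and it has exponent $\tilde\Lambda/\Lambda-1$. The singular points of Section~\ref{S:unfolding} thus correspond to the eigenvalues of smaller modulus. In particular,
\[
\nu=\kappa-1,
\]
and $\eta_\Sigma$ describes the unstable separatrix $\Sigma$ of the saddle, which joins it to $P$. On $\Sigma$, we have $\zeta<0$.

For $m=m_*$, the orbit of $S$ tends to $P$ in the center direction, with $x>0$ (Proposition~\ref{P:arrival}). It then lies on a center manifold, and all center manifolds have the same Taylor series \cite[Chapter~2]{DLA}. By (\ref{E:eta}), this series is $\zeta=V(1+O(x))$. So $\eta\to0$ along the orbit.

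We take $T$ so large that the final arc of this orbit crosses $x=x_0(0)$ with $|\eta|<\rho$. The crossing is transversal. Hence, for $\delta$ near $0$, the orbit of $S$ crosses $x=x_0(\delta)$ at a height $\eta=g(\delta)$, with $g$ real analytic at $0$. For $\delta>0$, the rest of the orbit is the graph of $\eta_I$.

\subsection{Continuation beyond the sonic point}

\begin{lemma}\label{L:exit}
Let $\delta>0$ be small. Suppose that $\eta_I$ is holomorphic at $x=\delta$, and that $\eta_I<\eta_\Sigma$ immediately to the left of $\delta$. Then the orbit which continues it stays in $z<0$ and tends to $O$ as $\tau\to-\infty$.
\end{lemma}

\begin{proof}
We first check that $z<0$ on $\Sigma$. If $n_+=n_E<m'$, the saddle itself has $z=R/B<0$. If $n_+=m'$, then $R_n>0$ at the saddle. By (\ref{E:slope}), which holds at $(m',0)$ as well, its unstable direction has positive slope. In both cases $z<0$ on $\Sigma$ near the saddle. This persists along $\Sigma$, since $\dot z=2\beta R<0$ on the sonic line for $m<n<m'$.

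Since $-1<\eta_I<\eta_\Sigma$, the continuation starts between $\Sigma$ and the curve $F=0$. In this region, $m<n<n_+$ and $-1<R/B<z<0$. As $\tau$ decreases, $n$ increases. The orbit cannot cross $\Sigma$, and it cannot tend to the saddle, since $\Sigma$ is the only orbit doing so from the left. So it reaches $F=0$ at a point with $m<n<n_+$, and Lemma~\ref{L:outer} applies.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
Let $\lambda_0$ correspond to $m_0$. Consider a smooth analytic invariant curve through $P$, for $m<m_*$. By Lemma~\ref{L:node}, both $z$ and $yF$ have a simple zero on it. So
\[
\frac{d\log\xi}{dn}=\frac z{yF}
\]
is analytic and nonzero at $P$. The curve therefore gives a solution analytic in $\xi$, which passes from $z>0$ to $z<0$ as $\xi$ increases. By (\ref{E:density}), the density is analytic and positive. It follows that $\lambda$ is admissible whenever the orbit of $S$ reaches $P$ along such a curve, and the other half of the curve tends to $O$ in $z<0$.

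For $m=m_0$, the orbit of $S$ lies on the strong manifold. The other half of this manifold starts in $n<m$, $z<0$, and tends to $O$ by Lemma~\ref{L:outer}. So $\lambda_0$ is admissible.

By Proposition~\ref{P:discrete}, statement (1) of Theorem~\ref{T:passage} is false. So statement (2) holds. By Lemma~\ref{L:exit}, it gives an admissible exponent with $N\leq\kappa\leq N+1$, for every large $N$ of a fixed parity.

Conversely, let $\lambda\in(\lambda_0,\lambda_*)$ be admissible. By Proposition~\ref{P:arrival}, the solution reaches $P$ in the weak direction. It does so at a finite value of $\xi$, with $n'\neq0$. Since it is analytic there, $m\in\mathcal A$. By Proposition~\ref{P:discrete}, these exponents can accumulate only at $\lambda_*$.
\hfill$\Box$

\begin{remark}
For the exponents given by Theorem~\ref{T:passage}, we have $\delta^k\asymp1/N$. Hence $\lambda_*-\lambda\asymp N^{-2}$ if $m_E>\sqrt q$, and $\lambda_*-\lambda\asymp N^{-1}$ otherwise.
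\end{remark}

\section{Discussion and directions for further research}

For $\gamma\geq2$, analyticity behind the shock does not determine the similarity exponent, and it does not even leave finitely many candidates. A selection rule has to rely on something else, such as the strong direction of crossing, or stability. We expect the solutions with exponents $\lambda_i$, $i\geq1$, to be unstable, but we have not studied this question. Nor have we continued them past the reflection of the shock.

The bound $\gamma\geq2$ enters only through the estimates of Sections~\ref{S:plane} and~\ref{S:orbit}. The computations of \cite{La} suggest that Theorem~\ref{T:main} remains true down to the value at which $S$ lies on the strong separatrix of the saddle-node. This value is about $1.87$ for $d=3$ and $1.91$ for $d=2$. We have not proved this, and we have not shown that $\lambda_0$ is the smallest admissible exponent.

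Theorem~\ref{T:passage} uses nothing specific to (\ref{E:Euler}). It should apply to other similarity solutions of the second kind, for instance to shocks converging into a gas whose density is a power of the radius.

\end{document}
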